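\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{dfn*}{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Dir}{\mathcal{E}}
\newcommand{\Trel}{T_{\mathrm{rel}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\scal}[1]{\langle #1\rangle}

\begin{document}

\title{The Relaxation Time of Solid-on-Solid and Other Convex Interfaces Via Concentration}
\author{Claude}
\date{Autonomous unpublished manuscript}
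\maketitle

\begin{abstract}
The heat-bath dynamics of real-valued gradient interfaces is studied for even convex potentials which need not be uniformly convex. First, on a box of side $N$ in $\Z^d$ with zero boundary values, the relaxation time is shown to be of order $N^2$ in every dimension, with no logarithmic correction. This holds for the solid-on-solid potential $|t|$, and more generally for every non-constant even convex potential with bounded second differences. Second, using two recent theorems on log-concave measures, the relaxation time on any graph of bounded degree is shown to be comparable to the inverse of its first Dirichlet eigenvalue. This covers a class of super-quadratic potentials as well, and in particular $|t|^p$ for all $1\le p<\infty$. The main tools are a stability principle for the Poincar\'e inequality under symmetric mixtures, proved on the level of concentration, and a dimension-free comparison between the Gibbs sampler and the Langevin dynamics which tolerates non-smooth potentials.
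\end{abstract}

\section{Introduction}

Let $\mu$ denote a probability measure on $\R^n$. Its Gibbs sampler, or heat-bath dynamics, is the Markov process in which each coordinate is resampled at rate one from its conditional law given the others. Writing $\Var_i$ for the conditional variance in the $i$-th coordinate, the Dirichlet form of this process is
\[
\Dir(f):=\sum_{i=1}^n\E\,\Var_i f .
\]
The \emph{relaxation time} $\Trel(\mu)$ is the least constant such that $\Var f\le \Trel\,\Dir(f)$ for all $f\in L^2(\mu)$. The corresponding quantity for the Langevin diffusion is the Poincar\'e constant $C_P(\mu)$, the least constant such that $\Var f\le C_P\,\E|\nabla f|^2$ for all locally Lipschitz $f\in L^2(\mu)$.

Such dynamical estimates contain static information. When the one-dimensional conditional laws satisfy a uniform Poincar\'e inequality, one has the chain
\begin{multline}\label{eq:chain}
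\text{Bound on }\Trel\ \Rightarrow\ \text{Bound on }C_P\ \Rightarrow\ \text{Concentration of Lipschitz functions}\\
\Rightarrow\ \text{Concentration of linear functions}.
\end{multline}
The lower levels are much easier to reach, since they survive averaging over a random environment, and since events of small probability may be ignored there. A spectral gap, on the other hand, is sensitive to every region of the configuration space, however unlikely.

This is the obstacle in the study of random interfaces whose potential is convex but not uniformly so. A rough interface of linear size $N$ is expected to relax in time $N^2$, and this is a theorem for one-dimensional convex interfaces \cite{CLL}. In dimension $d\ge2$ it has, to the best of our knowledge, remained open even for the real-valued solid-on-solid model. The purpose of this work is to prove it, by starting low in (\ref{eq:chain}) and using convexity to climb back up.

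\subsection{Setup}

Consider a finite simple graph with vertex set $\Lambda\sqcup\partial\Lambda$ and edge set $E$. We assume throughout that every edge meets $\Lambda$, and that every vertex of $\Lambda$ has degree at most $D$ and is joined by a path to $\partial\Lambda$. A function $\phi\in\R^\Lambda$ is extended by zero to $\partial\Lambda$. Each edge $e=(x,y)$ is given an orientation, and we write $\phi_e:=\phi_x-\phi_y$. The first Dirichlet eigenvalue is
\[
\lambda=\lambda(\Lambda):=\min\Big\{\sum_{e\in E}\psi_e^2\ ;\ \psi\in\R^\Lambda,\ |\psi|=1\Big\}\in(0,D].
\]
A finite $\Lambda\subset\Z^d$ is always equipped with the nearest-neighbour edges meeting it. For the box $\Lambda_N:=\{1,\dots,N\}^d$, the eigenvalue $\lambda$ is of order $N^{-2}$.

Given an even convex $V:\R\to\R$ with $V(0)=0$, the interface is the probability measure
\[
d\mu_\Lambda(\phi):=\frac1Z e^{-H(\phi)}\,d\phi,\qquad H(\phi):=\sum_{e\in E}V(\phi_e).
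\]

\begin{dfn*}
We call $V$ of \emph{type A} if $V\not\equiv0$ and $V(t+1)-2V(t)+V(t-1)$ is bounded in $t$.\\
We call $V$ of \emph{type B} if $V\in C^2$, $\liminf_{t\to\infty}V''(t)>0$ and $V''(t)=o(V(t))$ as $t\to\infty$.
\end{dfn*}

The basic example of type A is the solid-on-solid potential $\beta|t|$, at any inverse temperature $\beta>0$. Others are $|t|^p$ for $1\le p\le2$, and $(|t|-1)_+$. Potentials of this type may have corners, flat pieces and linear tails. Type B contains $|t|^p$ for $p\ge2$ and all non-zero even convex polynomials vanishing at the origin.

\subsection{The relaxation time of an interface}

Our results are the following. The implied constants depend only on $V$ and on $d$ or $D$.
\begin{enumerate}
\item If $V$ is of type A, then in every dimension $d\geq 1$,
\[
\Trel(\mu_{\Lambda_N})\simeq C_P(\mu_{\Lambda_N})\simeq N^2
\]
(Theorem \ref{thm:box}). The upper bounds persist for boundary values which admit an extension of bounded Dirichlet energy (Corollary \ref{cor:bc}).
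\item If $V$ is of type A or B, then on every graph as above,
\[
\Trel(\mu_\Lambda)\simeq C_P(\mu_\Lambda)\simeq 1/\lambda(\Lambda)
\]
(Theorems \ref{thm:graphA} and \ref{thm:graphB}). Up to constants, the interface thus relaxes exactly as fast as the Gaussian free field on the same graph.
\end{enumerate}
The second item relies on two theorems from preprints of 2026, quoted in Section \ref{sec:pre}. The first does not. We do not treat hard-core potentials, macroscopic tilts or integer-valued heights; see Remark \ref{rem:open}.

\subsection{Two transference principles}

Two general statements about log-concave measures are proved along the way. The first (Theorem \ref{thm:gibbs}) reverses the first arrow in (\ref{eq:chain}): if $\partial_iH$ increases by at most $K\geq1$ over a unit step in the $i$-th coordinate, then $\Trel\le2+6K^2C_P$. No pointwise bound on the Hessian enters.

The second (Theorem \ref{thm:mix}) concerns an even log-concave measure which is a mixture of even measures. It says that a Poincar\'e inequality for \emph{most} of the components passes to the mixture, whatever the remaining components may be. This is what removes the logarithm caused by rare large gradients.

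\subsection{Organization}

Section \ref{sec:pre} recalls earlier work and the results we quote, and records some a-priori estimates. The two transference principles are proved in Sections \ref{sec:gibbs} and \ref{sec:mix}. Potentials of type A are handled in Section \ref{sec:A}, and those of type B in Section \ref{sec:B}.

\section{Preliminaries}\label{sec:pre}

In statements about general log-concave measures, $c,C>0$ are universal constants. In statements about interfaces they may depend on $V$ and on $d$ or $D$, but never on $\Lambda$. Their values may vary between occurrences, and $A\simeq B$ stands for $cB\le A\le CB$.

\subsection{Definitions and Notation}

We call a probability measure $\mu$ on $\R^n$ \emph{smooth log-concave} if it has density proportional to $e^{-H}$, with $H:\R^n\to\R$ smooth and convex. Put $L:=\Delta-\scal{\nabla H,\nabla\,\cdot}$ and $P_t:=e^{tL}$. We use the following standard facts (see \cite{BGL,CFM}). The operator $L$ is essentially self-adjoint on $C_c^\infty(\R^n)$, and $\{Lu\,;\,u\in C_c^\infty\}$ is dense in the mean-zero subspace of $L^2(\mu)$. Hence
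\begin{equation}\label{eq:dual}
\Var f=\sup_{u\in C_c^\infty,\ u\neq0}\frac{(\E fLu)^2}{\E(Lu)^2}.
\end{equation}
For $u\in C_c^\infty$, Bochner's identity and the Poincar\'e inequality give
\begin{equation}\label{eq:bochner}
\E(Lu)^2=\E|\nabla^2u|^2+\E\scal{\nabla^2H\,\nabla u,\nabla u},\qquad \E|\nabla u|^2\le C_P\,\E(Lu)^2 ,
\end{equation}
where $|\nabla^2u|$ is the Hilbert--Schmidt norm. The inequality $\E|\nabla^2u|^2\le\E(Lu)^2$ extends to the whole domain of $L$. Finally, $P_t$ does not increase Lipschitz constants.

We write $\KL(\nu|\mu)$ for relative entropy, and $\Ent(h^2):=\E h^2\log(h^2/\E h^2)$.

\subsection{Known Results on Interfaces}

When $d=1$, Caputo, Labb\'e and Lacoin \cite{CLL} computed the spectral gap of the heat-bath dynamics exactly, for convex potentials of polynomial growth. There the gradients are exchangeable and a linear function is an eigenfunction. For $d\ge2$ this structure survives in the Gaussian case (see \cite{GG}), but not in general. If $c\le V''\le C$, the order $N^2$ follows from the Brascamp--Lieb inequality \cite{BL} for the Langevin dynamics, and from the work of Ascolani, Lavenant and Zanella \cite{ALZ} for the Gibbs sampler. For several discrete surface models, the time scale $N^{2+o(1)}$ was obtained in \cite{CMT,LT}.

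Without uniform convexity, static fluctuation bounds were obtained by Brydges and Spencer \cite{BS}, Magazinov and Peled \cite{MP} and Sellke \cite{Sellke}, among others. The first and last of these works represent the interface as a mixture indexed by random conductances, as we shall do. Barthe and Klartag \cite{BK} proved a Poincar\'e inequality for even log-concave perturbations of products of Gaussian mixtures, with a loss logarithmic in the dimension. For the solid-on-solid model this gives $C_P\le CN^2\log N$. For such Gaussian mixtures, the logarithm may now also be removed by combining covariance estimates with Theorem \ref{thm:KLS} below. Neither argument addresses the heat-bath dynamics.

\subsection{From Concentration to Functional Inequalities}

The technique of perturbing a measure on the level of concentration, and then returning to a functional inequality by convexity, is due to E.~Milman. We need two of his results.

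\begin{thm}[\cite{Mil09}]\label{thm:milman}
There is a universal $c_0\in(0,1]$ such that every log-concave probability measure $\mu$ on $\R^n$ admits a $1$-Lipschitz function $f$ with $\Var f\ge c_0\,C_P(\mu)$.
\end{thm}

\begin{thm}[{\cite[Section 5.2]{Mil12}}]\label{thm:entropy}
For log-concave probability measures $\mu,\nu$ on $\R^n$,
\[
C_P(\nu)\le C\big(1+\KL(\nu|\mu)\big)^2C_P(\mu).
\]
\end{thm}

The next two theorems start from the lowest level of (\ref{eq:chain}). The first is the solution of the Kannan--Lov\'asz--Simonovits conjecture, and is used only in Theorem \ref{thm:graphA}. The second is used only in Section \ref{sec:B}.

\begin{thm}[\cite{BKL,BaK,SZ}]\label{thm:KLS}
Every log-concave probability measure on $\R^n$ satisfies $C_P\le C\|\Cov\|_{op}$.
\end{thm}

\begin{thm}[\cite{OAI}]\label{thm:LSI}
Let $X$ be a centered log-concave random vector with a density, such that $\E e^{\scal{\theta,X}}\le e^{a^2|\theta|^2/2}$ for all $\theta$. Then $\Ent(h^2)\le Ca^2\,\E|\nabla h|^2$ for all $h\in C_c^\infty$.
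\end{thm}

\subsection{Smoothing and A-priori Estimates}\label{sub:apriori}

Multiplying all heights by a constant leaves $\Trel$ unchanged, and multiplies $C_P$ by a constant. We may therefore assume that $V(1/2)>0$ in type A, and that $V''\ge c$ outside $[-1,1]$ in type B. Let $V_\delta$ be the convolution of $V$ with an even smooth probability density supported in $[-\delta,\delta]$, $\delta\le1/2$. Then $V\le V_\delta\le V(|\cdot|+1)$. Moreover, there are $\alpha\in(0,1]$ and $K\ge1$, independent of $\delta$, such that $V_\delta$ satisfies, according to the type,
\begin{align}
&V'(1)\ge\alpha,\qquad V'(t+1)-V'(t)\le K\quad\forall t; \tag{A}\\
&V''\ge\alpha\ \text{ outside }[-2,2],\qquad V''(t)+6V'(|t|+6)\le K+\frac{V(t)}{2D}\quad\forall t. \tag{B}
\end{align}
For (B), note that $V'(t)^2=2\int_0^tV''V'=o(V(t)^2)$, so that $V'=o(V)$ and $V(t+7)/V(t)\to1$.

As $\delta\to0$, the interface measures converge in total variation and in second moments, by dominated convergence. For bounded $f$, the quantity $\E\Var_xf$ is the minimum of $\E(f-g)^2$ over functions $g$ independent of $\phi_x$ with $|g|\le\|f\|_\infty$, so it converges too. Thus upper bounds on $\Trel$ and $C_P$ pass to the limit, with any fixed boundary values. So do the lower bounds below, which involve only second moments. \emph{In all proofs we henceforth assume that $V\geq0$ is smooth and satisfies} (A) \emph{or} (B).

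\begin{lem}\label{lem:apriori}
For every edge $e$, we have $\E e^{V(\phi_e)/2}\le C$, $\E\phi_e^2\le C$ and $\E V''(\phi_e)\le C$. Under {\rm(A)}, we have $\E V''(\phi_e+z)\le C$ for all $z\in\R$, even if the boundary values are arbitrary.
\end{lem}
\begin{proof}
By Pr\'ekopa's theorem, the density of $\phi_e$ is $e^{-V}$ times an even log-concave function. The latter is non-increasing on $\R_+$, so $\E e^{V(\phi_e)/2}\le\int e^{-V/2}/\int e^{-V}\le C$. This bounds $\E\phi_e^2$, and under (B) also $\E V''(\phi_e)$.

Assume (A), let $x\in\Lambda$ be an endpoint of $e$, and let $\rho=e^{-U}$ be the conditional density of $\phi_x$ given the other heights. Within distance $1$ of a mode we have $|U'|\le DK$, whence $\max\rho\le\frac32DK$. By unimodality, $\sum_{k\in\Z}\max_{[k,k+1]}\rho\le1+3DK$. Since $V''$ has integral at most $K$ on each unit interval, $\E V''(\phi_e+z)\le K(1+3DK)$.
\end{proof}

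\begin{lem}\label{lem:lower}
For $V$ of either type, $\Trel(\mu_\Lambda)\ge c/\lambda$ and $C_P(\mu_\Lambda)\ge c/\lambda$.
\end{lem}
\begin{proof}
Let $\psi$ be a unit vector attaining $\lambda$, and let $f:=\scal{\psi,\phi}$. Then $|\nabla f|=1$ and $\Dir(f)\le\max_e\E\phi_e^2\le C$. Integrating by parts in the direction $\psi$ gives $\E[f\,\partial_\psi H]=1$ and
\[
\E(\partial_\psi H)^2=\sum_e\psi_e^2\,\E V''(\phi_e)\le C\lambda .
\]
By the Cauchy--Schwarz inequality, $\Var f=\E f^2\ge c/\lambda$.
\end{proof}

\section{From the Poincar\'e Inequality to the Gibbs Sampler}\label{sec:gibbs}

We use the $L^2$ duality method (cf.\ \cite{CFM,Klartag}), splitting the generator into its one-dimensional parts.

\begin{lem}\label{lem:split}
Let $\mu\propto e^{-H}$ be smooth log-concave, and assume that
\begin{equation}\label{eq:split}
\sum_i\E\big[(\partial_{ii}u)^2+\partial_{ii}H\,(\partial_iu)^2\big]\le M\,\E(Lu)^2\qquad\forall u\in C_c^\infty .
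\end{equation}
Then $\Trel(\mu)\le M$.
\end{lem}
\begin{proof}
Write $Lu=\sum_iL_iu$ with $L_iu:=\partial_{ii}u-\partial_iH\,\partial_iu$. Let $\E_i$ denote conditional expectation given all coordinates but the $i$-th. Then $\E_iL_iu=0$. By the one-dimensional Bochner identity, the left side of (\ref{eq:split}) equals $\sum_i\E(L_iu)^2$. Therefore
\[
(\E fLu)^2=\Big(\sum_i\E\big[(f-\E_if)L_iu\big]\Big)^2\le M\,\Dir(f)\,\E(Lu)^2,
\]
and (\ref{eq:dual}) concludes the proof.
\end{proof}

\begin{thm}\label{thm:gibbs}
Let $\mu\propto e^{-H}$ be smooth log-concave on $\R^n$, let $1_i$ denote the $i$-th basis vector, and assume that for some $K\ge1$,
\[
\partial_iH(\phi+1_i)-\partial_iH(\phi)\le K\qquad\forall\phi,\ \forall i .
\]
Then $\Trel(\mu)\le2+6K^2C_P(\mu)$.
\end{thm}
\begin{proof}
Let $U$ be the restriction of $H$ to a line in a coordinate direction, and let $\|\cdot\|$ be the norm of $L^2(e^{-U}dt)$. For $h\in C_c^\infty(\R)$, integration by parts gives
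\[
S^2:=\int(h'^2+U''h^2)e^{-U}=\|h'-U'h\|^2,\qquad \|h'\|\le S .
\]
The function $m(t):=U(t+1)-U(t)-U'(t)$ takes values in $[0,K]$, and $U''\le K-m'$. Hence
\[
\int U''h^2e^{-U}\le K\|h\|^2+\int mh\,\big(h'+(h'-U'h)\big)e^{-U}\le K\|h\|^2+2K\|h\|S .
\]
Since $2K\|h\|S\le2K^2\|h\|^2+S^2/2$, we obtain $S^2\le2\|h'\|^2+6K^2\|h\|^2$.

Apply this to $h=\partial_iu$ on each line in the $i$-th direction, integrate over the lines, and sum over $i$. The left side of (\ref{eq:split}) is then at most $2\E|\nabla^2u|^2+6K^2\E|\nabla u|^2$. By (\ref{eq:bochner}), this is at most $(2+6K^2C_P)\E(Lu)^2$.
\end{proof}

\begin{cor}\label{cor:gibbs}
For an interface satisfying {\rm(A)}, with arbitrary boundary values, $\Trel\le2+6D^2K^2C_P$.
\end{cor}

\section{Interlude: Symmetric Mixtures Via Concentration}\label{sec:mix}

An odd function has mean zero under every even measure, so it does not feel the randomness of the component in a mixture of even measures. An even function has an odd gradient, and may be reached through Bochner's identity. These observations come from \cite{Klartag,BK}. We apply them to a Lipschitz function rather than to an eigenfunction, which allows us to discard the bad components.

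\begin{thm}\label{thm:mix}
There are universal $\eps_0,C>0$ with the following property. Let $\mu=\int\mu_\omega\,d\P(\omega)$ be smooth log-concave, where each $\mu_\omega$ is an even probability measure. If $C_P(\mu_\omega)\le A$ on an event of probability at least $1-\eps_0$, then $C_P(\mu)\le CA$.
\end{thm}
\begin{proof}
Put $P:=C_P(\mu)<\infty$. Let $f$ and $c_0$ be as in Theorem \ref{thm:milman}, and set
\[
t:=c_0P/4,\qquad u:=P_tf,\qquad \eps_0:=(c_0/32)^2 .
\]
The function $u$ is smooth and $1$-Lipschitz. By the spectral theorem and $\E|\nabla f|^2\le1$, we have $\E(f-u)^2\le t$ and $\E(Lu)^2\le1/t$. Since $\Var f\ge4t$, it follows that
\[
\Var u\ge t,\qquad \E|\nabla^2u|^2\le1/t .
\]
Let $v$ and $w$ be the odd and even parts of $u$. Both are $1$-Lipschitz. Since $\mu$ is even, $\E|\nabla^2w|^2\le1/t$ and $\Var u=\E v^2+\Var w$.

Call $\omega$ good if it belongs to the given event. The function $v$ has mean zero under $\mu_\omega$, so $\int v^2d\mu_\omega\le A$ for good $\omega$. The Poincar\'e inequality for $\mu$, applied to $v$ and then to $v^2$, gives $\E v^2\le P$ and $\E v^4\le5P^2$. Using the Cauchy--Schwarz inequality on the bad event, we get
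\[
\E v^2\le A+3\sqrt{\eps_0}\,P .
\]
The field $\nabla w$ is odd and bounded by $1$. Applying the Poincar\'e inequality of each good component to its coordinates,
\[
\Var w\le P\,\E|\nabla w|^2\le P\big(\eps_0+A\,\E|\nabla^2w|^2\big)\le\eps_0P+4A/c_0 .
\]
Altogether $t\le5A/c_0+4\sqrt{\eps_0}P=5A/c_0+t/2$. Thus $P\le40A/c_0^2$.
\end{proof}

\section{Potentials of at Most Quadratic Growth}\label{sec:A}

Throughout this section $V$ is of type A. Two kinds of degeneracy must be overcome: the tails of $V$ may be linear, and its bottom may be flat. The first is handled by a mixture representation, and the second by the following elementary inequality.

\begin{lem}\label{lem:hardy}
Let $U:\R\to\R$ be smooth and convex, with $U'(t+1)-U'(t)\le K'$ for all $t$. Let $g\ge0$ be a function with $g\ge k>0$ outside an interval of length $4$. Then for all $h\in C_c^\infty(\R)$,
\[
\int h^2e^{-U}\le32\,e^{24K'}(1+1/k)\int(h'^2+gh^2)e^{-U}.
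\]
\end{lem}
\begin{proof}
After a translation and a reflection, the interval is $I=[-2,2]$ and $U'(0)\le0$. Then $U'\le6K'$ on $(-\infty,6]$, so $e^{-U(t)}\le e^{24K'}e^{-U(t+r)}$ for $t\in I$ and $r\in[0,4]$. Also
\[
h(t)^2\le2h(t+4)^2+8\int_0^4h'(t+r)^2dr .
\]
Multiplying and integrating over $t\in I$ gives
\[
\int_Ih^2e^{-U}\le e^{24K'}\Big(2\int_{\R\setminus I}h^2e^{-U}+32\int h'^2e^{-U}\Big).
\]
It remains to use $h^2\le gh^2/k$ outside $I$.
\end{proof}

\subsection{Random Resistances}

Given positive numbers $R=(R_e)_{e\in E}$, define on $\R^\Lambda$ the dual quadratic forms
\[
Q_R(\psi):=\sum_e\frac{\psi_e^2}{R_e},\qquad Q_R^*(\theta):=\sup_{\psi\ne0}\frac{\scal{\theta,\psi}^2}{Q_R(\psi)} .
\]

\begin{prop}\label{prop:res}
For every $q\ge1$, we may write $\mu_\Lambda=\int\mu_\kappa\,d\P(\kappa)$ with even smooth log-concave measures $\mu_\kappa$, and find $R_e=R_e(\kappa)>0$ with $\E R_e^q\le C(V,D,q)$, so that
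\begin{equation}\label{eq:res}
\Var_{\mu_\kappa}f\le2D\int Q_R^*(\nabla f)\,d\mu_\kappa
\end{equation}
for all locally Lipschitz $f\in L^2(\mu_\kappa)$.
\end{prop}

\begin{proof}
\emph{The mixture.} Put $\beta:=\min(\alpha,1/(672q))$. Fix a smooth even $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Define $W$ by
\[
W(0)=W'(0)=0,\qquad W'':=\frac{\beta\chi V''}{\int_0^\infty\chi V''}.
\]
As $\int_0^\infty\chi V''\ge V'(1)\ge\beta$, both $W$ and $V-W$ are even, convex and non-negative. Moreover $|W'|\le\beta$, with equality outside $(-2,2)$. Set $a:=1+W$. We use the classical formula
\begin{equation}\label{eq:levy}
\int_0^\infty\frac{1}{\sqrt{4\pi s^3}}\exp\Big(-\frac{b^2}{4s}-r^2s\Big)\,ds=\frac{e^{-rb}}{b}\qquad(r\ge0,\ b>0).
\end{equation}
With $m(ds):=(4\pi s^3)^{-1/2}e^{-1/(4s)}ds$, it yields
\[
e^{-V}=e\int_0^\infty e^{-V_s}\,m(ds),\qquad V_s:=V-W+sa^2 .
\]
Each $V_s$ is even and convex. We have $(a^2)''=2W'^2+2aW''$, with $a\le3$ on the support of $W''$ and $\int W''=2\beta$. Therefore
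\begin{equation}\label{eq:Vs}
V_s''\ge2\beta^2s\ \text{ outside }[-2,2],\qquad V_s'(t+1)-V_s'(t)\le K+14\beta s .
\end{equation}
Give the pair $(\phi,\kappa)\in\R^\Lambda\times(0,\infty)^E$ the joint law proportional to
\[
\prod_e e^{-V_{\kappa_e}(\phi_e)}\,m(d\kappa_e)\,d\phi .
\]
Then $\phi$ has law $\mu_\Lambda$. Let $\mu_\kappa$ be its conditional law given $\kappa$; this measure is even and smooth log-concave.

\smallskip
\emph{The resistances.} For each edge $e$, choose an endpoint $x(e)\in\Lambda$, and put
\[
R_e:=32\Big(1+\frac1{2\beta^2\kappa_e}\Big)\exp\Big(24DK+336\beta\sum_{e'\ni x(e)}\kappa_{e'}\Big).
\]
Given $\phi$, the $\kappa_e$ are independent, with laws $e^{a-sa^2}m(ds)$ where $a=a(\phi_e)\in[1,1+V(\phi_e)]$. By (\ref{eq:levy}),
\[
\E[e^{\kappa_e}\,|\,\phi]=e^{a-\sqrt{a^2-1}}\le e,\qquad \E[e^{3/(16\kappa_e)}\,|\,\phi]=2e^{a/2}.
\]
The second identity and Lemma \ref{lem:apriori} bound all moments of $1/\kappa_e$. Since $672q\beta\le1$, the first identity and the Cauchy--Schwarz inequality now give $\E R_e^q\le C(V,D,q)$.

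\smallskip
\emph{The inequality.} Fix $\kappa$, and let $\E_\kappa$ and $L_\kappa$ refer to $\mu_\kappa$. Let $u\in C_c^\infty(\R^\Lambda)$ and $w:=\nabla u$. We regard $w$ as a function on $\Lambda$ depending on $\phi$, with edge differences $w_e$. Apply Lemma \ref{lem:hardy} in the variable $\phi_{x(e)}$, with $h=w_e$ and $g=V_{\kappa_e}''(\phi_e)$. By (\ref{eq:Vs}),
\[
\frac{\E_\kappa w_e^2}{R_e}\le\E_\kappa\big[(\partial_{x(e)}w_e)^2+V_{\kappa_e}''(\phi_e)\,w_e^2\big].
\]
If $x=x(e)$ and $y$ is the other endpoint, then $(\partial_xw_e)^2\le2(\partial_{xx}u)^2+2(\partial_{xy}u)^2$, the last term being absent when $y\in\partial\Lambda$. Hence $\sum_e(\partial_{x(e)}w_e)^2\le2D|\nabla^2u|^2$. Summing over $e$ and using (\ref{eq:bochner}),
\[
\E_\kappa Q_R(w)\le2D\,\E_\kappa(L_\kappa u)^2 .
\]
Finally, $(\E_\kappa fL_\kappa u)^2=(\E_\kappa\scal{\nabla f,w})^2\le\E_\kappa Q_R^*(\nabla f)\cdot\E_\kappa Q_R(w)$, and (\ref{eq:res}) follows from (\ref{eq:dual}).
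\end{proof}

\subsection{Subsets of the Lattice}

The largest resistance grows with $\Lambda$, and bounding every $R_e$ by it would spoil the order. On the lattice, an $\ell^d$ average suffices.

\begin{lem}\label{lem:sobolev}
For every finite $\Lambda\subset\Z^d$, every $R$ and every $\psi\in\R^\Lambda$,
\[
|\psi|^2\le C_d\,|\Lambda|^{1/d}\,\|R\|_{\ell^d(E)}\,Q_R(\psi).
\]
\end{lem}
\begin{proof}
Let $r:=2d/(d-1)$, with $r=\infty$ if $d=1$. The discrete Gagliardo--Nirenberg inequality states that $\|F\|_{d/(d-1)}\le\sum_e|F_e|$ for finitely supported $F$. Applying it to $F=\psi^2$, and then using the Cauchy--Schwarz and H\"older inequalities,
\[
\|\psi\|_r^2\le\sum_{e=(x,y)}|\psi_e|\,(|\psi_x|+|\psi_y|)\le Q_R(\psi)^{1/2}\big(C_d\|R\|_d\,\|\psi\|_r^2\big)^{1/2}.
\]
Thus $\|\psi\|_r^2\le C_d\|R\|_d\,Q_R(\psi)$. To conclude, note that $|\psi|^2\le|\Lambda|^{1/d}\|\psi\|_r^2$.
\end{proof}

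\begin{thm}\label{thm:box}
Let $V$ be of type A and let $d\ge1$. For every finite $\Lambda\subset\Z^d$, both $\Trel(\mu_\Lambda)$ and $C_P(\mu_\Lambda)$ are at most $C|\Lambda|^{2/d}$. In particular, for all $N\ge1$,
\[
cN^2\le\Trel(\mu_{\Lambda_N})\le CN^2,\qquad cN^2\le C_P(\mu_{\Lambda_N})\le CN^2,
\]
where $c,C>0$ depend only on $V$ and $d$.
\end{thm}
\begin{proof}
Apply Proposition \ref{prop:res} with $q=d$. As $|E|\le2d|\Lambda|$, Markov's inequality shows that $\|R\|_d\le C|\Lambda|^{1/d}$ with probability at least $1-\eps_0$. On this event, Lemma \ref{lem:sobolev} gives $Q_R^*(\theta)\le C|\Lambda|^{2/d}|\theta|^2$ for all $\theta$, and so $C_P(\mu_\kappa)\le C|\Lambda|^{2/d}$ by (\ref{eq:res}). Theorem \ref{thm:mix} transfers this bound to $\mu_\Lambda$, and Corollary \ref{cor:gibbs} transfers it to $\Trel$. The lower bounds are given by Lemma \ref{lem:lower}.
\end{proof}

The symmetry of the interface was essential above, but may now be perturbed.

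\begin{cor}\label{cor:bc}
Let $V$ be of type A, let $h:\Lambda_N\cup\partial\Lambda_N\to\R$, and let $\mu^h$ denote the interface on $\Lambda_N$ with boundary values $h|_{\partial\Lambda_N}$. Then both $\Trel(\mu^h)$ and $C_P(\mu^h)$ are at most $C\big(1+\sum_eh_e^2\big)^2N^2$.
\end{cor}
\begin{proof}
Put $H_s(\phi):=\sum_eV(\phi_e+sh_e)$ and $Z_s:=\int e^{-H_s}$, and let $\E_s$ refer to $\nu_s:=e^{-H_s}/Z_s$. Then $\nu_0=\mu_{\Lambda_N}$, and $\nu_1$ is a translate of $\mu^h$. By Jensen's inequality,
\[
\KL(\nu_1|\nu_0)=\E_1(H_0-H_1)+\log(Z_0/Z_1)\le\E_1(H_0-H_1)+\E_0(H_1-H_0).
\]
Denote derivatives in $s$ by dots. The function $\log Z_s$ is even, and concave by Pr\'ekopa's theorem. Hence $\E_0\dot H_0=0$ and $\E_1\dot H_1\ge0$. Taylor's formula and Lemma \ref{lem:apriori} now give
\[
\KL(\nu_1|\nu_0)\le\int_0^1\big(r\,\E_1\ddot H_r+(1-r)\,\E_0\ddot H_r\big)\,dr\le C\sum_eh_e^2 .
\]
Combine Theorems \ref{thm:entropy} and \ref{thm:box} with Corollary \ref{cor:gibbs}.
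\end{proof}

\subsection{General Graphs}

Lemma \ref{lem:sobolev} has no analogue on an arbitrary graph, but by Theorem \ref{thm:KLS} it is enough to test linear functions.

\begin{thm}\label{thm:graphA}
Let $V$ be of type A. Then $\Trel(\mu_\Lambda)\simeq C_P(\mu_\Lambda)\simeq1/\lambda(\Lambda)$, with constants depending only on $V$ and $D$.
\end{thm}
\begin{proof}
Let $\theta\in\R^\Lambda$. By the definition of $\lambda$ and duality, there are numbers $(j_e)_{e\in E}$ with $\sum_ej_e^2\le|\theta|^2/\lambda$, such that $\scal{\theta,\psi}=\sum_ej_e\psi_e$ for all $\psi$. Consequently $Q_R^*(\theta)\le\sum_ej_e^2R_e$. Since $\scal{\theta,\phi}$ is odd, Proposition \ref{prop:res} with $q=1$ gives
\[
\Var\scal{\theta,\phi}=\E\Var_{\mu_\kappa}\scal{\theta,\phi}\le2D\sum_ej_e^2\,\E R_e\le C|\theta|^2/\lambda .
\]
Theorem \ref{thm:KLS} yields $C_P\le C/\lambda$. As $\lambda\le D$, Corollary \ref{cor:gibbs} yields $\Trel\le C/\lambda$. The lower bounds are again given by Lemma \ref{lem:lower}.
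\end{proof}

\section{Potentials of at Least Quadratic Growth}\label{sec:B}

For $V$ of type B, the term $\partial_{xx}H$ in (\ref{eq:split}) need not be bounded, even on average over unit intervals. We control it by a log-Sobolev inequality. The required concentration is obtained by triangular transport, in the manner of Talagrand \cite{Tal}, retaining the Jacobian remainder as in \cite{CE}.

\begin{prop}\label{prop:subg}
Let $V$ be of type B. Then $\E e^{\scal{\theta,\phi}}\le\exp(C|\theta|^2/\lambda)$ for all $\theta\in\R^\Lambda$.
\end{prop}
\begin{proof}
Let $\nu$ be the probability measure proportional to $e^{\scal{\theta,\phi}}\mu_\Lambda$. Order the vertices of $\Lambda$, and let $T$ be the Knothe--Rosenblatt map from $\mu_\Lambda$ to $\nu$. Each $T_x$ is increasing in $\phi_x$ and independent of the later coordinates. Put $w:=T(\phi)-\phi$, and define
\[
\Psi_e:=V(\phi_e+w_e)-V(\phi_e)-V'(\phi_e)w_e,\qquad \Phi_x:=\min\big((\partial_xw_x)^2,|\partial_xw_x|\big).
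\]
The change of variables formula gives $\KL(\nu|\mu_\Lambda)=\E[H(T)-H-\sum_x\log\partial_xT_x]$. Integrate the term $\scal{\nabla H,w}$ by parts, and use $t-\log(1+t)\ge\frac14\min(t^2,|t|)$ for $t>-1$. This yields
\begin{equation}\label{eq:knothe}
\KL(\nu|\mu_\Lambda)\ge\sum_e\E\Psi_e+\frac14\sum_x\E\Phi_x .
\end{equation}

Fix an edge $e$, and let $x$ be the last of its endpoints in $\Lambda$. By triangularity, $\partial_xw_e=\pm\partial_xw_x$. Since $\Psi_e=w_e^2\int_0^1(1-r)V''(\phi_e+rw_e)\,dr$, condition (B) shows that
\[
\Psi_e\ge c\,w_e^2\qquad\text{whenever }|\phi_e|\ge3\text{ or }|w_e|\ge10 .
\]
At any other point $\phi$, the shifted point $\phi+6\cdot1_x$ satisfies the first condition, and
\[
|w_e(\phi)|\le|w_e(\phi+6\cdot1_x)|+\min\Big(10,\int_0^6|\partial_xw_x(\phi+r1_x)|\,dr\Big).
\]
Splitting the integral according to whether the integrand exceeds $1$, we see that the square of this minimum is at most $C\int_0^6\Phi_x(\phi+r1_x)\,dr$. Thus, at every point,
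\begin{equation}\label{eq:pointwise}
w_e(\phi)^2\le C\Big(\Psi_e(\phi)+\Psi_e(\phi+6\cdot1_x)+\int_0^6\Phi_x(\phi+r1_x)\,dr\Big).
\end{equation}
Let $Y(\phi):=\min_{0\le r\le6}e^{H(\phi)-H(\phi+r1_x)}$. Then $\E[Y(\phi)G(\phi+r1_x)]\le\E G$ for all $G\ge0$ and $r\in[0,6]$. By (B), H\"older's inequality and Lemma \ref{lem:apriori},
\[
\E Y^{-1}\le\E\exp\Big(6\sum_{e'\ni x}V'(|\phi_{e'}|+6)\Big)\le C .
\]
Together with (\ref{eq:pointwise}), this gives
\[
(\E w_e)^2\le\E Y^{-1}\cdot\E[Yw_e^2]\le C(\E\Psi_e+\E\Phi_x).
\]
As $\mu_\Lambda$ is even, $\E w$ is the barycenter $b$ of $\nu$. Summing over $e$ and using (\ref{eq:knothe}), we find that $\lambda|b|^2\le\sum_eb_e^2\le C\KL(\nu|\mu_\Lambda)$. Therefore
\[
\log\E e^{\scal{\theta,\phi}}=\scal{\theta,b}-\KL(\nu|\mu_\Lambda)\le|\theta||b|-c\lambda|b|^2\le C|\theta|^2/\lambda .\qedhere
\]
\end{proof}

\begin{thm}\label{thm:graphB}
Let $V$ be of type B. Then $\Trel(\mu_\Lambda)\simeq C_P(\mu_\Lambda)\simeq1/\lambda(\Lambda)$, with constants depending only on $V$ and $D$.
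\end{thm}
\begin{proof}
By Proposition \ref{prop:subg} and Theorem \ref{thm:LSI}, we have $\Ent(h^2)\le C\lambda^{-1}\E|\nabla h|^2$, and in particular $C_P\le C/\lambda$. Next, $\partial_{xx}H=\sum_{e\ni x}V''(\phi_e)$ satisfies $\E e^{\partial_{xx}H}\le C$, by (B), H\"older's inequality and Lemma \ref{lem:apriori}. The entropy inequality then gives
\[
\E[\partial_{xx}H\,h^2]\le\Ent(h^2)+\E h^2\cdot\log\E e^{\partial_{xx}H}\le C\lambda^{-1}\E|\nabla h|^2+C\,\E h^2 .
\]
Take $h=\partial_xu$ and sum over $x$. By (\ref{eq:bochner}), the left side of (\ref{eq:split}) is at most
\[
(1+C\lambda^{-1})\,\E|\nabla^2u|^2+C\,\E|\nabla u|^2\le C\lambda^{-1}\E(Lu)^2 .
\]
Lemmas \ref{lem:split} and \ref{lem:lower} complete the proof.
\end{proof}

\begin{rem}\label{rem:open}
Several natural cases are not covered. For hard-core potentials, such as that of uniformly random Lipschitz functions, the left side of (\ref{eq:split}) acquires infinite boundary terms. A macroscopic tilt destroys the symmetry used in Theorem \ref{thm:mix}, and has too large an energy for Corollary \ref{cor:bc} to give the right order. Integer-valued models lack the convexity on which every step above relies. Finally, our results concern the spectral gap, and do not determine the worst-case mixing time.
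\end{rem}

\end{document}
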